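\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dX}{\dot X_1}
\newcommand{\sdc}{\sigma^{\mathrm{dc}}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

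\begin{document}

\title[The dc-conductivity for the Anderson model]
{The dc-conductivity for the Anderson model with Cauchy disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model with a potential that contains an independent
Cauchy component of arbitrary width $\lambda>0$. We construct a finite
dc-conductivity at every energy, prove Ohm's law for the Landauer conductance,
and show that the shot noise of a conducting sample is exactly one third of the
Poisson value. For almost every $\lambda$ we prove that the same conductivity is
the density of the conductivity measure at frequency zero, and that the mean
square displacement divided by time converges to the value given by the Einstein
relation. Neither localization nor weak disorder is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the direct-current conductivity of the Anderson model at
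energies where localization may fail. The linear response of the model to an
electric field is encoded in a finite measure $\Sigma_\mu^T$ on the frequency
axis, the conductivity measure \cite{KLM}. Klein and M\"uller \cite{KM} defined
it for every Fermi energy $\mu$, also at temperature $T=0$. The dc-conductivity
ought to be its density at frequency zero. The same number ought to determine
how fast a wave packet spreads (the Einstein relation) and the conductance of a
long sample (Ohm's law). Localization forces the dc-conductivity to vanish
\cite{FS,AG,CGH}. Without localization, to our knowledge, none of these three
limits was known to exist at fixed disorder in dimension $d\ge3$.

We prove that they exist and agree if the potential has an independent Cauchy
component of width $\lambda>0$, which may be arbitrarily small. We construct a
finite function $\sdc_\lambda$ of the energy such that, for Lebesgue-a.e.\
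$\lambda$,
\begin{gather}
 \lim_{\nu\downarrow0}\tfrac1\nu\,\Sigma_\mu^0([0,\nu])=\sdc_\lambda(\mu)
 \quad\text{for a.e.\ }\mu\in\RR,\label{I1}\\
 \lim_{t\to\infty}\tfrac1t\,\EE\,\|X_1\ee^{-\ii tH_\lambda}\delta_0\|^2
 =2\int_\RR\sdc_\lambda(E)\,\dd E.\label{I2}
\end{gather}
Moreover, for \emph{every} $\lambda$ and every energy $E$, the transmission
eigenvalues $\tau_n$ of a wide sample of length $L\to\infty$ and cross section
$A$ satisfy
\begin{equation}\label{I3}
 \frac LA\sum_n\tau_n\to2\pi\sdc_\lambda(E),\qquad
 \frac LA\sum_n\tau_n(1-\tau_n)\to\frac13\cdot2\pi\sdc_\lambda(E).
\end{equation}
The second sum is the shot noise power. The factor $\frac13$ was predicted for
diffusive metals in \cite{BB,Nag}, and its universality was argued in
\cite{Naz}; it reflects Dorokhov's bimodal law \cite{D}. These derivations are
semiclassical or assume weak scattering. By \eqref{I3} the value $\frac13$ is
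exact whenever the model conducts, however strong the disorder.

The results have three limitations. We do not prove that $\sdc_\lambda>0$ for
$d\ge3$ and weak disorder, so \eqref{I2} gives the existence of the limit in
the quantum diffusion conjecture \cite{Si}, but not its positivity. We cannot
remove the null set of $\lambda$ in \eqref{I1} and \eqref{I2}. Finally, the
compactly supported distributions of \cite{KM} are covered only after a Cauchy
variable is added to them.

Diffusion has been proved at weak coupling up to times that depend on the
coupling \cite{ESY,BDH}, and Ohm's law has been derived in a scaling limit for
wires \cite{BBD}. For the uniform distribution, the preprints \cite{O1,O2}
establish absolutely continuous spectrum at weak disorder for $d\ge3$ and pure
point spectrum for $d=2$.

Our method trades Cauchy disorder for absorption, as in Lloyd's formula
\cite{L}; see \cite{Sa} for a continuous interpolation of this kind. Averaging
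over one Cauchy variable, or one reflection phase, is known to reproduce
B\"uttiker's voltage probe \cite{Bu,RK,FSPB}, and \cite{FSPB} points out that
this identity fails for several probes. For the dissipated power it survives as
an inequality. This is the single-port comparison of \cite[Section~3]{O2}, where
a truncated version is used to show that a related energy has a limit. The upper
bounds in Theorem~\ref{thm1} follow directly from it. We extend the inequality
to the generating function of \cite{Naz}, whose symmetry goes back to \cite{W}.
The extension holds for both real and imaginary values of the parameter, and
these two cases bound the shot noise from opposite sides.

\section{Definitions and Results}

Let $-\Delta$ be the adjacency operator of $\ZZ^d$, $d\ge1$, and consider on
$\ell^2(\ZZ^d)$ the random self-adjoint operators
\begin{equation}
 H_\lambda:=-\Delta+U+\lambda C,\qquad\lambda\ge0 .
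\end{equation}
The potential $U$ consists of bounded, independent, identically distributed
random variables, and may be zero. The variables $C_x$ are independent of each
other and of $U$, with density $\pi^{-1}(1+v^2)^{-1}$. We write $X_1$ for the
first coordinate of the position, $\dX:=\ii[H_\lambda,X_1]=\ii[-\Delta,X_1]$ for
the velocity, $G_\lambda(z):=(H_\lambda-z)^{-1}$, and
$\cT(A):=\EE\langle\delta_0,A\delta_0\rangle$ for the trace per unit volume.

The velocity-velocity correlation measure $\Phi_\lambda$ is the symmetric
positive measure on $\RR^2$, of total mass $2$, determined by
\begin{equation}\label{Phi}
 \int\Phi_\lambda(\dd a\,\dd b)\,f(a)g(b)
 =\cT\bigl(\dX f(H_\lambda)\dX g(H_\lambda)\bigr)
\end{equation}
for bounded Borel functions $f,g$; see Appendix~\ref{appA}. Let
$f_\mu^T(E):=(\ee^{(E-\mu)/T}+1)^{-1}$ for $T>0$ and
$f_\mu^0:=\chi_{]-\infty,\mu]}$. The conductivity measure is
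\begin{equation}\label{Sigma}
 \Sigma_\mu^T(B):=\pi\int_{a\ne b}\Phi_\lambda(\dd a\,\dd b)\,
 \Bigl|\frac{f_\mu^T(a)-f_\mu^T(b)}{a-b}\Bigr|\,\chi_B(a-b).
\end{equation}
The definition in \cite{KM} has an additional atom at $0$, built from the
restriction of $\Phi_\lambda$ to the diagonal. It vanishes here by
Theorem~\ref{thm1}(ii). As in \cite{KM}, Fubini's Theorem gives
\begin{equation}\label{conv}
 \Sigma_\mu^T(B)=\int_\RR\dd E\,(-f_\mu^T)'(E)\,\Sigma_E^0(B)
 \qquad\text{for }T>0.
\end{equation}

For $z=E+\ii\eta$ in the upper half-plane $\CC_+$ let
$P_z(a):=\pi^{-1}\Im(a-z)^{-1}$ be the Poisson kernel. The regularized
Kubo--Greenwood conductivity is
\begin{equation}\label{KG}
 \sigma_\lambda(z):=\frac{\eta^2}{\pi}\,\EE\|X_1G_\lambda(z)\delta_0\|^2
 =\pi\int\Phi_\lambda(\dd a\,\dd b)\,P_z(a)P_z(b).
\end{equation}
We first remove the regularization along a path on which the width of the
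disorder and the imaginary part of the energy have a constant sum.

\begin{definition}\label{def}
The \emph{dc-conductivity} at energy $E\in\RR$ and width $\lambda>0$ is
\begin{equation}
 \sdc_\lambda(E):=\inf_{0<\gamma\le\lambda}\sigma_{\lambda-\gamma}(E+\ii\gamma).
\end{equation}
\end{definition}

The proofs of the following theorems are given in Section~\ref{secProofs}.

\begin{theorem}\label{thm1}
Let $\lambda>0$ and $E\in\RR$.
\begin{enumerate}
\item The map $\gamma\mapsto\sigma_{\lambda-\gamma}(E+\ii\gamma)$ is
nondecreasing on $]0,\lambda]$. The function $\sdc_\lambda(E)$ is finite and
upper semicontinuous in $(E,\lambda)$, and
\begin{gather}
 \sdc_{\lambda+\eta}(E)\le\sigma_\lambda(E+\ii\eta)
 \le\sigma_0\bigl(E+\ii(\lambda+\eta)\bigr)\quad\text{for all }\eta>0,
 \label{sandwich}\\
 \limsup_{\CC_+\ni z\to E}\sigma_\lambda(z)\le\sdc_\lambda(E).\label{limsup}
\end{gather}
\item The measure $\Phi_\lambda$ gives no weight to the diagonal, and there is
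$M_\lambda<\infty$ such that
\begin{equation}\label{dom}
 \Sigma_\mu^0([0,\nu])\le\frac{M_\lambda\,\nu}{1+\mu^2}
 \quad\text{for all }\mu\in\RR\text{ and }0<\nu\le1.
\end{equation}
\end{enumerate}
\end{theorem}

The next theorem identifies $\sdc_\lambda$ with the transport coefficients of
the fixed operator $H_\lambda$.

\begin{theorem}\label{thm2}
The following holds for Lebesgue-a.e.\ $\lambda>0$.
\begin{enumerate}
\item For Lebesgue-a.e.\ $\mu\in\RR$,
\begin{equation}\label{T0}
 \lim_{\eta\downarrow0}\sigma_\lambda(\mu+\ii\eta)
 =\lim_{\nu\downarrow0}\tfrac1\nu\,\Sigma_\mu^0([0,\nu])=\sdc_\lambda(\mu).
\end{equation}
\item For all $T>0$ and $\mu\in\RR$,
\begin{equation}
 \lim_{\nu\downarrow0}\tfrac1\nu\,\Sigma_\mu^T([0,\nu])
 =\int_\RR\dd E\,(-f_\mu^T)'(E)\,\sdc_\lambda(E).
\end{equation}
\item If $g$ is a Schwartz function or $g=1$, then
\begin{equation}\label{diff}
 \lim_{t\to\infty}\tfrac1t\,
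 \EE\|X_1\ee^{-\ii tH_\lambda}g(H_\lambda)\delta_0\|^2
 =2\int_\RR\dd E\,|g(E)|^2\,\sdc_\lambda(E).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Let $n_\lambda>0$ be the density of states, so that
$\EE\|g(H_\lambda)\delta_0\|^2=\int|g|^2n_\lambda\,\dd E$. Then \eqref{diff}
says that states of energy $E$ have the diffusion constant
$\sdc_\lambda(E)/n_\lambda(E)$. This is the Einstein relation. No time average
is taken in \eqref{diff}.
\item We prove \eqref{T0} at every Lebesgue point $(\mu,\lambda)$ of $\sdc$. In
particular, it can fail only where $\sdc$ is discontinuous.
\end{enumerate}
\end{remark}

We turn to the Landauer conductance. Let $d\ge2$ and
\[
 \Lambda:=\{-L+1,\dots,2L\}\times\{1,\dots,N\}^{d-1}.
\]
The \emph{sample} is the part of $\Lambda$ with $1\le x_1\le L$. The left and
right \emph{leads} are the parts with $x_1\le0$ and $x_1>L$. We denote the three
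indicator functions by $\chi_{\mathrm s},\chi_{\mathrm l},\chi_{\mathrm r}$. In
the leads we replace the Cauchy potential by $-\ii\lambda$, which amounts to
attaching a wide-band reservoir to each of their sites:
\begin{equation}\label{bar}
 K:=(H_0-E)|_\Lambda+\lambda C\chi_{\mathrm s}
 -\ii\lambda(\chi_{\mathrm l}+\chi_{\mathrm r}),\qquad
 \bt:=2\ii\lambda\,\chi_{\mathrm r}K^{-1}\chi_{\mathrm l}.
\end{equation}
The matrix $K$ is always invertible. Indeed, if $K\psi=0$, then
$\Im\langle\psi,K\psi\rangle=0$ shows that $\psi$ vanishes on the leads, and the
equation then gives $\psi=0$ layer by layer. The \emph{transmission eigenvalues}
$\tau_n\in[0,1]$ are the eigenvalues of $\bt^*\bt$, and the conductance is
$\frac1{2\pi}\sum_n\tau_n$.

\begin{theorem}\label{thm3}
Let $d\ge2$, $\lambda>0$ and $E\in\RR$. As $L\to\infty$ with $N\ge L^4$ we have,
in $\mathrm L^2(\PP)$,
\begin{align}
 \frac{L}{N^{d-1}}\sum_n\tau_n&\to2\pi\sdc_\lambda(E),\label{ohm}\\
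 \frac{L}{N^{d-1}}\sum_n\tau_n^2&\to\frac23\cdot2\pi\sdc_\lambda(E).\label{fano}
\end{align}
In particular, if $\sdc_\lambda(E)>0$, the Fano factor
$\sum_n\tau_n(1-\tau_n)/\sum_n\tau_n$ converges to $\frac13$ in probability.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $\sdc_\lambda(E)>0$, it follows that channels with $\tau_n\ge\frac12$
carry asymptotically at least one third of the conductance, although the average
transmission per channel is of order $1/L$.
\item The limits \eqref{ohm} and \eqref{fano} are the first two moments of
Dorokhov's density $\pi\sdc_\lambda(E)/(\tau\sqrt{1-\tau})$. We do not determine
the higher moments.
\end{enumerate}
\end{remark}

\section{Proofs}\label{secProofs}

The formulas involving $\Phi_\lambda$ and Lloyd's formula are collected in
Appendix~\ref{appA}, and the locality estimates in Appendix~\ref{appB}. The
letters $c$ and $M$ denote positive constants that may change from line to line.

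We begin in finite dimensions. Let $\Lambda$ be a finite set, $h$ a real
symmetric matrix on $\CC^\Lambda$, and $\gamma\ge0$ a function on $\Lambda$ such
that $K=h-\ii\gamma$ is invertible. This is automatic if $\gamma>0$. Since
$\Im K^{-1}=(K^{-1})^*\gamma K^{-1}$, the scattering matrix
\begin{equation}\label{S}
 S:=1+2\ii\sqrt\gamma\,K^{-1}\sqrt\gamma
\end{equation}
is unitary, and it is symmetric. For a real function $\vp$ on $\Lambda$, thought
of as a voltage, the dissipated power is
\begin{equation}\label{energy}
 \cE:=\tfrac12\sum_ye_y,\qquad e_y:=\sum_x|S_{xy}|^2(\vp_x-\vp_y)^2 .
\end{equation}
Suppose that $0\le\vp\le1$, and let $\theta\in\CC$ with $|\theta|\le\frac12$.
Put
\[
 B_{xy}:=S_{xy}\bigl(\cosh\theta(\vp_x-\vp_y)-1\bigr).
\]
Expanding $B$ in repeated commutators of $S$ with $\vp$ and using
$\|[\vp,A]\|\le\|A\|$, we get $\|B\|\le\cosh\frac12-1<\frac12$. Hence we may
define
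\begin{equation}
 Z(\theta):=\frac{\det(S+B)}{\det S},\qquad
 \cF(\theta):=\theta^{-2}\log Z(\theta):=\theta^{-2}\tr\log(1+S^*B).
\end{equation}
We have $|\tr\log(1+S^*B)-\tr S^*B|\le\|B\|_{\mathrm{HS}}^2$, and therefore
\begin{equation}\label{FE}
 |\cF(\theta)-\cE|\le M|\theta|^2\sum_{x,y}|S_{xy}|^2(\vp_x-\vp_y)^4
\end{equation}
with a universal constant $M$. Thus $\cF$ is an even analytic function with
$\cF(0)=\cE$, bounded by a universal multiple of $|\Lambda|$.

All three theorems rest on the following lemma. It is essential that $\theta^2$
may have either sign.

\begin{lemma}\label{lemKey}
Let $0<\gamma'\le\gamma$, and let $C_x$, $x\in\Lambda$, be independent standard
Cauchy variables. Define $\cF'$ and $\cE'$ with $h+(\gamma-\gamma')C$ and
$\gamma'$ in place of $h$ and $\gamma$. If $\theta^2\in[-\frac14,\frac14]$, then
$\cF(\theta)$ and $\cF'(\theta)$ are real, and
\begin{equation}\label{key}
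 \EE\,\cF'(\theta)\le\cF(\theta).
\end{equation}
In particular, $\EE\,\cE'\le\cE$ for every real function $\vp$.
\end{lemma}

\begin{proof}
Let $m:=\ee^{-2\theta\vp}$ and
\[
 D(\theta):=\begin{pmatrix}\gamma m^{-1}&h\\-h&\gamma m\end{pmatrix}.
\]
With $k:=\gamma^{-1/2}h\gamma^{-1/2}$ we have $S=(k+\ii)(k-\ii)^{-1}$ and
\begin{gather*}
 \det D(\theta)=(\det\gamma)^2\,\det m^{-1}\,\det(m+kmk),\\
 2(m+kmk)=(k-\ii)(mS+Sm)(k-\ii).
\end{gather*}
Since $\frac12m^{-1/2}(mS+Sm)m^{-1/2}=S+B$, it follows that
\begin{equation}\label{ZD}
 Z(\theta)=\det D(\theta)/\det D(0).
\end{equation}
So $Z$ is real for real $\theta$ and, being even, also for imaginary $\theta$.
It has no zeros and $Z(0)=1$. Hence $Z>0$ and $\cF$ is real on both axes.

By conditioning it suffices to prove \eqref{key} when $\gamma'$ differs from
$\gamma$ at a single site $y$. Let $\delta:=\gamma_y-\gamma_y'$. We regard $D$
as a $\Lambda\times\Lambda$ matrix of $2\times2$ blocks, and let $D^{(y)}$ be
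the matrix with the site $y$ deleted. Its Hermitian part is positive definite,
so it is invertible. The Schur complement of $D^{(y)}$ in $D$ has the form
\[
 \begin{pmatrix}\gamma_yu+p&h_{yy}+b\\-h_{yy}-b'&\gamma_yu^{-1}+q\end{pmatrix},
 \qquad u:=\ee^{2\theta\vp_y},
\]
where $p,q,b,b'$ do not depend on $\gamma_y$ and $h_{yy}$. As $h$ is symmetric,
$D^\top$ is obtained from $D$ by conjugating each block with
$\operatorname{diag}(1,-1)$. The Schur complement inherits this symmetry, so
$b'=b$. Hence
\begin{equation}\label{schur}
 \det D=\det D^{(y)}\cdot\bigl(A(\gamma_y)^2+(h_{yy}+b)^2\bigr),\qquad
 A(s)^2:=(su+p)(su^{-1}+q).
\end{equation}

Let $\theta$ be real. Then $p,q,b$ are real. Moreover $p,q\ge0$, because $D$
with $\gamma_y$ replaced by $0$ has a nonnegative Hermitian part, and so has its
Schur complement. Taking $A\ge0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{hyp}
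 A(\gamma_y'+\delta)\ge A(\gamma_y')+\delta .
\end{equation}
Let $\theta$ be imaginary. Then $\overline D$ is obtained from $D$ by
conjugating each block with
$\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. Hence $b$ is real,
$q=\overline p$, and $A(s)=|su+p|$ with $|u|=1$. The triangle inequality gives
\begin{equation}\label{sph}
 A(\gamma_y'+\delta)\le A(\gamma_y')+\delta .
\end{equation}
For $\theta=0$ both inequalities hold. Finally, Poisson's formula for the
harmonic function $\log|\cdot|$ gives, for $A\ge0$ and $v\in\RR$,
\[
 \EE\log\bigl(A^2+(v+\delta C_y)^2\bigr)=\log\bigl((A+\delta)^2+v^2\bigr).
\]
Let $D'$ be the matrix $D$ of the primed system. By
\eqref{schur}--\eqref{sph}, the difference
$\EE\log|\det D'(\theta)|-\log|\det D(\theta)|$ is nonpositive for real
$\theta$, nonnegative for imaginary $\theta$, and zero for $\theta=0$. In view
of \eqref{ZD}, division by $\theta^2$ yields \eqref{key} for $\theta\neq0$. The
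case $\theta=0$ follows by bounded convergence, and it extends to all real $\vp$
by translation and scaling.
\end{proof}

We now pass to $\ZZ^d$, with $\lambda>0$ and $E$ fixed. Let
$\gamma\colon\ZZ\to\,]0,\lambda]$ have period $\ell$, and let
$\vp\colon\ZZ\to\RR$ have increments of period $\ell$. We regard both as
functions of $x_1$. Define $S$ and $e_y$ by \eqref{S} and \eqref{energy} for the
operator
\begin{equation}\label{Kgamma}
 K=H_0-E+(\lambda-\gamma)C-\ii\gamma
\end{equation}
on $\ell^2(\ZZ^d)$. With $\widehat x_1$ the first unit vector, the mean power
per site is
\[
 \be(\gamma,\vp):=\frac1{2\ell}\sum_{j=1}^\ell\EE\,e_{j\widehat x_1}.
\]
If $\gamma$ is constant, \eqref{KG} shows that
\begin{equation}\label{eKG}
 \be(\gamma,x_1)=2\pi\,\sigma_{\lambda-\gamma}(E+\ii\gamma).
\end{equation}

\begin{lemma}\label{lemPer}
If $0<\gamma'\le\gamma\le\lambda$, then $\be(\gamma',\vp)\le\be(\gamma,\vp)$.
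\end{lemma}

\begin{proof}
If $C'$ is an independent copy of $C$, then
$(\lambda-\gamma)C+(\gamma-\gamma')C'$ has the law of $(\lambda-\gamma')C$. So
Lemma~\ref{lemKey} compares the values of $\EE\,\cE$ for the restrictions of the
two operators \eqref{Kgamma} to a cube $\Lambda$. By Remark~\ref{remLoc},
$|\Lambda|^{-1}\EE\,\cE$ converges to $\be$ as $\Lambda\uparrow\ZZ^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The monotonicity follows from Lemma~\ref{lemPer} and \eqref{eKG}. Applied with
$\lambda+\eta$ in place of $\lambda$, it gives \eqref{sandwich}, and also
\[
 \sigma_\lambda(E'+\ii\eta)\le\sigma_{\lambda+\eta-\gamma}(E'+\ii\gamma)
 \qquad\text{for }0<\eta\le\gamma\le\lambda .
\]
The function $(\lambda,z)\mapsto\sigma_\lambda(z)$ is continuous on
$[0,\infty[\,\times\CC_+$, since by Remark~\ref{remLoc} it is a locally uniform
limit of its finite-volume versions. Letting $E'+\ii\eta\to E$ and then
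minimizing over $\gamma$, we get \eqref{limsup}. As an infimum of continuous
functions, $\sdc$ is upper semicontinuous. This proves part (i).

The measure $\Phi_0$ has compact support. Thus \eqref{sandwich} and \eqref{KG}
give $\sigma_\lambda(\mu+\ii r)\le M/(1+\mu^2)$ for $0<r\le1$, with $M$
depending on $\lambda$. Since $P_{\mu+\ii r}\ge(2\pi r)^{-1}$ on
$[\mu-r,\mu+r]$, we obtain
\begin{equation}\label{squares}
 \Phi_\lambda\bigl([\mu-r,\mu+r]^2\bigr)\le4\pi r^2\sigma_\lambda(\mu+\ii r)
 \le\frac{Mr^2}{1+\mu^2}.
\end{equation}
Covering the diagonal by such squares shows that it has measure zero. By
\eqref{Sigma},
\begin{equation}\label{triangle}
 \Sigma_\mu^0([0,\nu])
 =\pi\int_{b\le\mu<a,\ a-b\le\nu}\frac{\Phi_\lambda(\dd a\,\dd b)}{a-b}.
\end{equation}
The part of the domain with $r/2<a-b\le r$ lies in $[\mu-r,\mu+r]^2$. Summing
over $r=2^{-j}\nu$, $j\ge0$, we get \eqref{dom}.
\end{proof}

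To prove Theorem~\ref{thm2} we magnify $\Phi_\lambda$ at a point $(\mu,\mu)$ of
the diagonal. For $\delta>0$ set
\[
 \Phi^{(\delta)}(B):=\delta^{-2}\,\Phi_\lambda\bigl((\mu,\mu)+\delta B\bigr)
 \quad\text{for Borel sets }B\subset\RR^2 .
\]

\begin{lemma}\label{lemBlow}
Let $(\mu,\lambda)$ be a Lebesgue point of $\sdc$ in $\RR\times\,]0,\infty[$,
and let $s:=\sdc_\lambda(\mu)$. Then, as $\delta\downarrow0$, we have
$\sigma_\lambda(\mu+\ii\delta)\to s$, and $\Phi^{(\delta)}$ converges vaguely to
$s/\pi$ times Lebesgue measure.
\end{lemma}

\begin{proof}
By \eqref{sandwich},
\[
 \sigma_\lambda\bigl(\mu+\delta(x+\ii y)\bigr)
 \ge\sdc_{\lambda+\delta y}(\mu+\delta x).
\]
The right-hand side converges to $s$ in $\mathrm L^1_{\mathrm{loc}}(\CC_+)$. By
\eqref{limsup} the left-hand side is at most $s+o(1)$, locally uniformly. Hence
\begin{equation}\label{L1}
 \sigma_\lambda(\mu+\delta\,\cdot)\to s
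 \quad\text{in }\mathrm L^1_{\mathrm{loc}}(\CC_+).
\end{equation}

For nonreal $z,w$ let
$F_\lambda(z,w):=\int\Phi_\lambda(\dd a\,\dd b)\,(a-z)^{-1}(b-w)^{-1}$. For
$z,z'\in\CC_+$, Lloyd's formula \eqref{lloyd} gives
$F_\lambda(z,z')=F_0(z+\ii\lambda,z'+\ii\lambda)$, and so
\begin{equation}\label{RP}
 2\pi^2\int\Phi_\lambda(\dd a\,\dd b)\,P_z(a)P_{z'}(b)
 =\Re F_\lambda(z,\overline{z'})-\Re F_0(z+\ii\lambda,z'+\ii\lambda).
\end{equation}
The last term is bounded by $2\lambda^{-2}$ and is continuous up to the real
axes. Let $\kappa:=\Re F_0(\mu+\ii\lambda,\mu+\ii\lambda)$.

Consider the holomorphic functions
$F^{(\delta)}(z,w):=F_\lambda(\mu+\delta z,\mu+\delta w)$ on
$\CC_+\times\CC_-$, where $\CC_-$ is the lower half-plane. By \eqref{RP} their
real parts are at least $-2\lambda^{-2}$. The numbers $F^{(\delta)}(z,\bar z)$
are real because $\Phi_\lambda$ is symmetric. By \eqref{RP}, \eqref{KG} and
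\eqref{sandwich} they are bounded. Hence the $F^{(\delta)}$ form a locally
bounded family.

Let $F^{(0)}$ be a locally uniform limit along a sequence $\delta\downarrow0$.
By \eqref{L1} and \eqref{RP} we have $F^{(0)}(z,\bar z)=2\pi s+\kappa$ for all
$z\in\CC_+$. A holomorphic function is determined by its values on the set
$\{w=\bar z\}$, so $F^{(0)}$ is equal to this constant. Using \eqref{RP} once
more, we conclude that
\begin{equation}\label{Pconv}
 \lim_{\delta\downarrow0}\pi\int\Phi^{(\delta)}(\dd a\,\dd b)\,P_z(a)P_{z'}(b)=s
 \qquad\text{for all }z,z'\in\CC_+ .
\end{equation}
The choice $z=z'=\ii$ gives the first claim. The functions $P_z/P_\ii$ span a
dense subspace of $C(\RR\cup\{\infty\})$. So \eqref{Pconv} implies that the
measures $P_\ii(a)P_\ii(b)\,\Phi^{(\delta)}(\dd a\,\dd b)$, whose masses are
bounded, converge weakly to $\frac s\pi P_\ii(a)P_\ii(b)\,\dd a\,\dd b$. This
gives the second claim.
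\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The function $\sdc$ is Borel and locally bounded. By the Lebesgue
Differentiation Theorem and Fubini's Theorem, for a.e.\ $\lambda$ the point
$(\mu,\lambda)$ is a Lebesgue point for a.e.\ $\mu$. We fix such a $\lambda$.

At a Lebesgue point, \eqref{triangle} reads
\[
 \tfrac1\nu\,\Sigma_\mu^0([0,\nu])
 =\pi\int_{b\le0<a,\ a-b\le1}\frac{\Phi^{(\nu)}(\dd a\,\dd b)}{a-b}.
\]
By \eqref{dom}, the region $a-b\le\eps$ contributes at most $M_\lambda\eps$,
uniformly in $\nu\le1$. On the rest of the domain the integrand is bounded, and
its discontinuities form a Lebesgue null set. The integral of $(a-b)^{-1}$ over
the whole triangle with respect to Lebesgue measure is $1$. Thus
Lemma~\ref{lemBlow} gives part (i). Part (ii) follows from \eqref{conv},
\eqref{dom} and dominated convergence.

For part (iii) we use \eqref{comm} with $f(a)=\ee^{-\ii ta}g(a)$. Since
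\[
 \frac{f(a)-f(b)}{a-b}=g(a)\,\frac{\ee^{-\ii ta}-\ee^{-\ii tb}}{a-b}+O(1)
\]
uniformly in $a,b,t$, it suffices to find the limit of
\begin{equation}\label{fejer}
 \frac1t\int_\RR\omega(\dd\nu)\,\frac{4\sin^2(t\nu/2)}{\nu^2},
\end{equation}
where $\omega$ is the image of $|g(a)|^2\Phi_\lambda(\dd a\,\dd b)$ under the
map $(a,b)\mapsto a-b$. We have $\omega(\{0\})=0$ by Theorem~\ref{thm1}(ii).
Inserting $1=(a-b)^{-1}\int_b^a\dd\mu$ and using \eqref{triangle}, we get
\[
 \omega(]0,\nu])=\frac1\pi\int_\RR\dd\mu\,\bigl(|g(\mu)|^2+O(\nu)\bigr)\,
 \Sigma_\mu^0([0,\nu]).
\]
By the symmetry of $\Phi_\lambda$ the same holds for $\omega([-\nu,0[)$. Let
$I:=\int|g|^2\sdc_\lambda\,\dd E$. By part (i) and \eqref{dom}, both quantities
are equal to $\nu(I/\pi+o(1))$ as $\nu\downarrow0$, and they are at most $M\nu$
for all $\nu>0$.

Hence the measures $\omega_t(B):=t\,\omega(B/t)$ converge vaguely to $I/\pi$
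times Lebesgue measure, and $\int_{|u|>R}u^{-2}\omega_t(\dd u)\le M/R$. It
follows that \eqref{fejer} converges to
\[
 \frac I\pi\int_\RR\dd u\,\frac{4\sin^2(u/2)}{u^2}=2I .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We write $s:=\sdc_\lambda(E)$ and
$a_k:=LN^{1-d}\,\EE\sum_n\tau_n^k$. For $0\le\gamma\le\lambda$ let $K^\gamma$ be
the matrix $K$ of \eqref{bar} with $\lambda C_x$ replaced by
$(\lambda-\gamma)C_x-\ii\gamma$ in the sample. Let $\bt^\gamma$, $\cE^\gamma$
and $\cF^\gamma$ be the corresponding quantities for the voltage
$\vp(x):=\min\{\max\{x_1/L,0\},1\}$.

\smallskip
\emph{Step 1: an upper bound for the generating function.}
For $\gamma=0$ the matrix $S$ is the identity on the sample, and on the leads it
has the block form
$\bigl(\begin{smallmatrix}r&\bt^\top\\\bt&r'\end{smallmatrix}\bigr)$. Writing
$\beta=\cosh\theta$, we find
\[
 \det(S+B)=\det\begin{pmatrix}r&\beta\bt^\top\\\beta\bt&r'\end{pmatrix}
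 =\det\begin{pmatrix}r&\bt^\top\\\beta^2\bt&r'\end{pmatrix}
 =\det S\,\det\bigl(1+(\beta^2-1)\bt^*\bt\bigr).
\]
Therefore, uniformly for $|\theta|\le\frac12$,
\begin{equation}\label{taylor}
\begin{split}
 \cF^0(\theta)&=\theta^{-2}\sum_n\log(1+\tau_n\sinh^2\theta)\\
 &=\sum_n\Bigl(\tau_n+\theta^2\bigl(\tfrac13\tau_n-\tfrac12\tau_n^2\bigr)
 +O(|\theta|^4\tau_n)\Bigr).
\end{split}
\end{equation}

Let $\theta^2\in[-\frac14,\frac14]$ and fix $0<\gamma\le\lambda$.
Lemma~\ref{lemKey} gives $\EE\,\cF^{\gamma'}(\theta)\le\EE\,\cF^\gamma(\theta)$
for $0<\gamma'\le\gamma$. By bounded convergence this also holds for
$\gamma'=0$. By \eqref{FE} and Lemma~\ref{lemLoc}(i),
\[
 |\cF^\gamma(\theta)-\cE^\gamma|\le M_\gamma L^{-4}|\Lambda|
 =3M_\gamma L^{-3}N^{d-1}.
\]
If $y$ is a site of the sample at distance $R$ from the leads and from the sides
of $\Lambda$, then Remark~\ref{remLoc} gives
\[
 \EE\,e_y=L^{-2}\bigl(4\pi\sigma_{\lambda-\gamma}(E+\ii\gamma)
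 +O(\ee^{-cR})\bigr).
\]
If $y$ lies in a lead at distance $R$ from the sample, then
$e_y=O(L^{-2}\ee^{-cR})$. The constants depend on $\gamma$, but not on $L$ and
$N$. Hence $LN^{1-d}\,\EE\,\cF^\gamma(\theta)$ converges to
$2\pi\sigma_{\lambda-\gamma}(E+\ii\gamma)$. Minimizing over $\gamma$, we obtain
\begin{equation}\label{upper}
 \limsup_{L\to\infty}LN^{1-d}\,\EE\,\cF^0(\theta)\le2\pi s
 \qquad\text{for all }\theta^2\in[-\tfrac14,\tfrac14].
\end{equation}
The case $\theta=0$ says that $\limsup a_1\le2\pi s$.

\smallskip
\emph{Step 2: the lower bound $\liminf a_1\ge2\pi s$.}
We fill $\ZZ^d$ with copies of the sample, separated by absorbing walls. Let $L$
be large, $w:=\lfloor\sqrt L\rfloor$, $\ell:=L+w$ and $\eps:=L^{-3}$. Divide
$\ZZ$ into the intervals
\[
 W_k:=k\ell+\{-w+1,\dots,0\},\qquad J_k:=k\ell+\{1,\dots,L\},\qquad k\in\ZZ .
\]
Let $\widetilde\gamma:=\lambda$ on the $W_k$ and $\widetilde\gamma:=\eps$ on the
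$J_k$, and let $\widetilde\vp:=k$ on $W_k\cup J_k$. The average of
$\widetilde\vp(\cdot+n)-\widetilde\vp$ over a period is $n/\ell$. For the
constant absorption $\eps$, the expectation $\EE|S_{xy}|^2$ depends only on
$x-y$. So Jensen's inequality, \eqref{eKG} and Lemma~\ref{lemPer} give
\begin{equation}\label{stair}
 2\pi s\,\ell^{-2}\le\ell^{-2}\,\be(\eps,x_1)\le\be(\eps,\widetilde\vp)
 \le\be(\widetilde\gamma,\widetilde\vp).
\end{equation}

Let $\widetilde K$ and $\widetilde S$ be the operators \eqref{Kgamma} and
\eqref{S} for $\widetilde\gamma$. By symmetry and covariance,
\begin{equation}\label{period}
 \ell\,\be(\widetilde\gamma,\widetilde\vp)
 =\sum_{j\in W_0\cup J_0}\ \sum_{x:\,x_1>L}\widetilde\vp(x_1)^2\,
 \EE|\widetilde S_{x,j\widehat x_1}|^2 .
\end{equation}
We write $O(L^{-\infty})$ for terms that are smaller than every power of $1/L$.
The terms of \eqref{period} are of three kinds.

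First, let $x_1>L+w$ or $j\le-w/2$. Every path from $j\widehat x_1$ to $x$ then
crosses at least $cw\,\widetilde\vp(x_1)$ layers of walls. By
Lemma~\ref{lemLoc}(i) these terms add up to $O(L^{-\infty})$.

Second, let $j\in J_0$ and $x_1\in W_1$. For $y=j\widehat x_1$ unitarity gives
\[
 \sum_{x\ne y}|\widetilde S_{xy}|^2=1-|\widetilde S_{yy}|^2
 \le2(1-\Re\widetilde S_{yy})=4\eps\Im(\widetilde K^{-1})_{yy}.
\]
By \eqref{lloyd} the expectation of the right-hand side is at most
$4\eps/\lambda$. So these terms add up to $O(L^{-2})$.

The remaining terms add up to
\[
 \Theta:=\sum_{-w/2<j\le0}
 \EE\|\chi_{\{x_1\in W_1\}}\widetilde S\delta_{j\widehat x_1}\|^2 ,
\]
and we conclude from \eqref{stair} that $\Theta\ge2\pi s/\ell-O(L^{-2})$.

The operators $\widetilde K$ and $K^\eps$ agree on the set
$Q:=\{x\in\Lambda;\ -w<x_1\le L+w\}$. Let $y\in Q$ satisfy $-w/2<y_1\le0$ and
have distance at least $L^{7/2}$ from the sides of $\Lambda$. In the notation of
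Lemma~\ref{lemLoc} we then have $\varrho(y,\partial Q)\ge c\sqrt L$, and part
(ii) of that lemma gives
\[
 \|\bt^\eps\delta_y\|^2\ge
 \|\chi_{\{x_1\in W_1\}}\widetilde S\delta_y\|^2-O(L^{-\infty}).
\]
Summing over these $y$ and using $N\ge L^4$, we get
\[
 N^{1-d}\,\EE\|\bt^\eps\|_{\mathrm{HS}}^2\ge(1-o(1))\,\Theta-O(L^{-\infty}).
\]

As a function of the diagonal entries of $K$ in the sample, $\bt$ is holomorphic
when they lie in the closed lower half-plane, since $K$ stays invertible. It has
norm at most $1$ there, being a block of a unitary matrix \eqref{S}. Write
$\lambda C$, in law, as $(\lambda-\eps)C+\eps C'$ with an independent copy $C'$.
By \eqref{cauchy} the average of $\bt$ over $C'$ is $\bt^\eps$. Jensen's
inequality now gives
$\EE\|\bt\|_{\mathrm{HS}}^2\ge\EE\|\bt^\eps\|_{\mathrm{HS}}^2$. Since
$L/\ell\to1$, it follows that $\liminf a_1\ge2\pi s$. Together with Step~1 we
have $a_1\to2\pi s$.

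\smallskip
\emph{Step 3: the second moment.}
We insert \eqref{taylor} and $a_1\to2\pi s$ into \eqref{upper}. The terms of
order zero in $\theta$ cancel, and what remains is
\[
 \limsup_{L\to\infty}\theta^2\bigl(\tfrac13a_1-\tfrac12a_2\bigr)
 \le Ms\,\theta^4
 \qquad\text{for all }\theta^2\in[-\tfrac14,\tfrac14].
\]
We divide by $|\theta^2|$ and let $\theta^2$ tend to $0$, once from above and
once from below. This gives $\frac13a_1-\frac12a_2\to0$, that is,
$a_2\to\frac23\cdot2\pi s$.

\smallskip
\emph{Step 4: concentration.}
Changing the potential at one site changes $\bt$ by a matrix of rank at most
one. The singular values of $\bt$ then interlace, so $\sum_n\tau_n^k$ changes by
at most $1$. By the Efron--Stein inequality its variance is at most
$|\Lambda|=3LN^{d-1}$. The variances of the left-hand sides of \eqref{ohm} and
\eqref{fano} are therefore at most $3L^3N^{1-d}\le3/L$. The theorem follows.
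\end{proof}

\appendix

\section{The correlation measure and Lloyd's formula}\label{appA}

We use the Hilbert space of measurable covariant operators with squared norm
$\EE\|A\delta_0\|^2$, described in \cite[Section~3]{BGKS} and
\cite[Appendix~A]{KM}. Left and right multiplication by bounded Borel functions
of $H_\lambda$ define two commuting projection-valued measures on this space.
Only bounded functions occur, so it does not matter that $H_\lambda$ is
unbounded. The measure $\Phi_\lambda$ is their joint spectral measure in the
vector $\dX$. It satisfies \eqref{Phi}, it is symmetric because $\cT$ is a
trace, and its mass is $\|\dX\delta_0\|^2=2$.

Since $\dX$ is bounded, we have
\[
 [X_1,\ee^{-\ii tH_\lambda}]
 =\int_0^t\dd s\,\ee^{-\ii(t-s)H_\lambda}\dX\,\ee^{-\ii sH_\lambda}.
\]
Let $f$ be the Fourier transform of a finite complex measure with a finite first
absolute moment. By superposition, and because $X_1\delta_0=0$,
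\begin{equation}\label{comm}
 \EE\|X_1f(H_\lambda)\delta_0\|^2
 =\int\Phi_\lambda(\dd a\,\dd b)\,\Bigl|\frac{f(a)-f(b)}{a-b}\Bigr|^2,
\end{equation}
where the quotient is $f'(a)$ on the diagonal. The choice $f(a)=(a-z)^{-1}$
gives the second equality in \eqref{KG}.

If $F$ is bounded and continuous on the closed lower half-plane and holomorphic
inside, Poisson's formula reads
\begin{equation}\label{cauchy}
 \EE\,F(C_x)=F(-\ii).
\end{equation}
We apply this at each site of a finite cube and then use the strong convergence
of the resolvents as the cube grows. For $z,z'\in\CC_+$, and for $K$ as in
\eqref{Kgamma}, we obtain Lloyd's formula \cite{L} in the form
\begin{equation}\label{lloyd}
\begin{gathered}
 \EE\,(K^{-1})_{yy}=\cT\bigl(G_0(E+\ii\lambda)\bigr),\\
 \cT\bigl(\dX G_\lambda(z)\dX G_\lambda(z')\bigr)
 =\cT\bigl(\dX G_0(z+\ii\lambda)\dX G_0(z'+\ii\lambda)\bigr).
\end{gathered}
\end{equation}

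\section{Locality estimates}\label{appB}

The following is a version of the Combes--Thomas estimate \cite{CT} for an
absorption that varies in space. Let $\Lambda\subset\ZZ^d$ be finite or
infinite, and let $K=-\Delta|_\Lambda+v-\ii\gamma$, where $v$ is an arbitrary
real function and $\gamma$ is bounded, with $\gamma\ge\eps>0$. Let $\varrho$ be
the path metric on $\Lambda$ in which the edge $\{x,y\}$ has length
$\frac1{8d}\min\{\gamma_x,\gamma_y,1\}$.

\begin{lemma}\label{lemLoc}
\begin{enumerate}
\item For all $y\in\Lambda$ we have
$\|\ee^{\varrho(y,\cdot)}K^{-1}\delta_y\|\le2/\eps$.
\item Let $K'$ be a second such operator, on a set $\Lambda'$. Suppose that the
functions $v$ and $\gamma$ of the two operators agree on
$Q\subset\Lambda\cap\Lambda'$. Let $\partial Q$ be the set of sites of $Q$ that
have a neighbor in $\ZZ^d\setminus Q$. Then
\[
 \|K^{-1}\delta_y-(K')^{-1}\delta_y\|
 \le8d\,\eps^{-2}\,\ee^{-\varrho(y,\partial Q)}\qquad\text{for all }y\in Q .
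\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f:=\min\{\varrho(y,\cdot),n\}$. Then $\ee^fK\ee^{-f}=K+R$, where $R$
couples only neighboring sites and
$|R_{xx'}|\le\frac1{4d}\min\{\gamma_x,\gamma_{x'}\}$. Hence
$|\langle\psi,R\psi\rangle|\le\frac12\langle\psi,\gamma\psi\rangle$, and
$|\Im\langle\psi,(K+R)\psi\rangle|\ge\frac\eps2\|\psi\|^2$. Taking
$\psi=\ee^fK^{-1}\delta_y$ and letting $n\to\infty$, we get (i).

Let $K_Q$ be the common restriction of $K$ and $K'$ to $Q$. The resolvent
identity and part (i), applied to $K_Q$, give
\[
 \|K^{-1}\delta_y-K_Q^{-1}\delta_y\|
 \le2d\,\eps^{-1}\|\chi_{\partial Q}K_Q^{-1}\delta_y\|
 \le4d\,\eps^{-2}\ee^{-\varrho(y,\partial Q)}.
\]
The same bound holds for $K'$, and (ii) follows.
\end{proof}

\begin{remark}\label{remLoc}
Let $\eps\le\gamma\le\lambda$ and $|\vp_x-\vp_{x'}|\le A|x-x'|$. By
Lemma~\ref{lemLoc}(i), the quantity $e_y$ of \eqref{energy} is at most $MA^2$,
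and the sites with $|x-y|\ge R/2$ contribute at most $MA^2\ee^{-cR}$ to it.
Combining this with part (ii), we see that $e_y$ changes by at most
$MA^2\ee^{-cR}$ if $\Lambda$, $v$, $\gamma$ and $\vp$ are changed, within these
bounds, only at distance $R$ or more from $y$. The constants depend only on
$\eps$, $\lambda$ and $d$.
\end{remark}

\begin{thebibliography}{BGKS}

\bibitem[AG]{AG} \textsc{M. Aizenman and G. M. Graf}, Localization bounds for an
electron gas, \emph{J. Phys. A} \textbf{31} (1998), 6783--6806.

\bibitem[BBD]{BBD} \textsc{S. Bachmann, M. Butz, and W. De Roeck}, Disordered
quantum wires: microscopic origins of the DMPK theory and Ohm's law,
\emph{J. Stat. Phys.} \textbf{148} (2012), 164--189.

\bibitem[BB]{BB} \textsc{C. W. J. Beenakker and M. B\"uttiker}, Suppression of
shot noise in metallic diffusive conductors, \emph{Phys. Rev. B} \textbf{46}
(1992), 1889--1892.

\bibitem[BDH]{BDH} \textsc{A. Black, R. Drogin, and F. Hern\'andez},
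Self-consistent equations and quantum diffusion for the Anderson model,
preprint, 2025.

\bibitem[BGKS]{BGKS} \textsc{J.-M. Bouclet, F. Germinet, A. Klein, and
J. H. Schenker}, Linear response theory for magnetic Schr\"odinger operators in
disordered media, \emph{J. Funct. Anal.} \textbf{226} (2005), 301--372.

\bibitem[Bu]{Bu} \textsc{M. B\"uttiker}, Role of quantum coherence in series
resistors, \emph{Phys. Rev. B} \textbf{33} (1986), 3020--3026.

\bibitem[CGH]{CGH} \textsc{J.-M. Combes, F. Germinet, and P. D. Hislop},
Conductivity and the current-current correlation measure, arXiv:1008.5344.

\bibitem[CT]{CT} \textsc{J.-M. Combes and L. Thomas}, Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators,
\emph{Commun. Math. Phys.} \textbf{34} (1973), 251--270.

\bibitem[D]{D} \textsc{O. N. Dorokhov}, On the coexistence of localized and
extended electronic states in the metallic phase, \emph{Solid State Commun.}
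\textbf{51} (1984), 381--384.

\bibitem[ESY]{ESY} \textsc{L. Erd\H os, M. Salmhofer, and H.-T. Yau}, Quantum
diffusion for the Anderson model in the scaling limit,
\emph{Ann. Henri Poincar\'e} \textbf{8} (2007), 621--685.

\bibitem[FSPB]{FSPB} \textsc{H. F\"orster, P. Samuelsson, S. Pilgram, and
M. B\"uttiker}, Voltage and dephasing probes: a full counting statistics
discussion, arXiv:cond-mat/0609544.

\bibitem[FS]{FS} \textsc{J. Fr\"ohlich and T. Spencer}, Absence of diffusion in
the Anderson tight binding model for large disorder or low energy,
\emph{Commun. Math. Phys.} \textbf{88} (1983), 151--184.

\bibitem[KLM]{KLM} \textsc{A. Klein, O. Lenoble, and P. M\"uller}, On Mott's
formula for the ac-conductivity in the Anderson model, \emph{Ann. of Math.}
\textbf{166} (2007), 549--577.

\bibitem[KM]{KM} \textsc{A. Klein and P. M\"uller}, The conductivity measure for
the Anderson model, arXiv:0709.3498.

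\bibitem[L]{L} \textsc{P. Lloyd}, Exactly solvable model of electronic states in
a three-dimensional disordered Hamiltonian: non-existence of localized states,
\emph{J. Phys. C} \textbf{2} (1969), 1717--1725.

\bibitem[Nag]{Nag} \textsc{K. E. Nagaev}, On the shot noise in dirty metal
contacts, \emph{Phys. Lett. A} \textbf{169} (1992), 103--107.

\bibitem[Naz]{Naz} \textsc{Yu. V. Nazarov}, Limits of universality in disordered
conductors, \emph{Phys. Rev. Lett.} \textbf{73} (1994), 134--137.

\bibitem[O1]{O1} \textsc{OpenAI}, Absolutely continuous spectrum for
weak-disorder Anderson models in dimensions at least three, preprint,
github.com/openai/math, 2026.

\bibitem[O2]{O2} \textsc{OpenAI}, Pure-point spectrum for the two-dimensional
Anderson model at every positive disorder, preprint, github.com/openai/math,
2026.

\bibitem[RK]{RK} \textsc{D. Roy and N. Kumar}, Random-phase reservoir and a
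quantum resistor: the Lloyd model, arXiv:0705.2815.

\bibitem[Sa]{Sa} \textsc{C. Sabot}, On a strange similarity between the
$H^{2|2}$-model and the Anderson model with Cauchy potential, arXiv:2611.27863.

\bibitem[Si]{Si} \textsc{B. Simon}, Schr\"odinger operators in the twenty-first
century, in \emph{Mathematical Physics 2000}, Imperial College Press, London,
2000, 283--288.

\bibitem[W]{W} \textsc{F. Wegner}, The mobility edge problem: continuous
symmetry and a conjecture, \emph{Z. Phys. B} \textbf{35} (1979), 207--210.

\end{thebibliography}

\end{document}
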